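\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}\newcommand{\one}{\mathbf 1}
\newcommand{\E}{\mathcal E}\newcommand{\R}{\mathcal R}\newcommand{\OO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}\newcommand{\fd}{\mathfrak d}\newcommand{\fk}{\mathfrak k}
\DeclareMathOperator{\bias}{bias}\DeclareMathOperator{\cost}{cost}\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title[Measure rigidity in dimension zero]{Measure rigidity in dimension zero and KMS states\\ for actions of congruence monoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

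\begin{abstract}
The low-temperature KMS states of the C*-algebras of congruence monoids are governed by the measures on a torus that are invariant under a group of units. The known rigidity theorems for these measures require positive entropy. We prove one that reaches far into dimension zero. If the field is not CM, its unit rank $r$ is large, and $\alpha>6/\log r$, then every singular invariant measure gives mass at least $\exp(-(\log 1/\rho)^{\alpha})$ to the small $\rho$-balls about almost every point. We also prove a version that is uniform in the measure and involves only one scale. It implies that finite orbits of size at least $\exp((\log q)^\alpha)$ consisting of points of order $q$ equidistribute, so the corresponding type I states converge to a type II state. It also gives cancellation, for all moduli $q$, in exponential sums over subgroups of $(\ZZ/q\ZZ)^*$ of this size that contain $r$ fixed primes.
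\end{abstract}
\maketitle

\section{Introduction}

Cuntz, Deninger and Laca \cite{CDL} described the low-temperature equilibrium states of the $ax+b$-semigroup of a ring of algebraic integers in terms of traces, and Bruce \cite{Bru} extended this to congruence monoids. Laca and Warren \cite{LW} showed that the extremal traces correspond to ergodic measures for the action of the units on a torus, together with characters of isotropy groups. Bruce, Laca and Takeishi \cite{BLT} then found that finite orbits give the states of type I, whose partition functions they computed, while all other ergodic measures give states of type II. What is missing is the list of those other measures. For a field that is not CM and has unit rank at least two, Haar measure is expected to be the only one \cite[Remark 5.4]{BLT}. This is the analogue for number fields of Furstenberg's $\times2,\times3$ problem \cite{Fur}.

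The problem is understood for measures of positive entropy, by the work of Rudolph and Johnson on the circle \cite{Rud,Joh} and of Katok--Spatzier and Einsiedler--Lindenstrauss on tori \cite{KS,EL}. These theorems show that an ergodic measure $\mu$ other than Haar measure has dimension zero, that is, $-\log\mu(B(x,\rho))=o(\log 1/\rho)$ almost everywhere. The effective versions in \cite{BLMV,Wan,BJ} control a proportion of the measure comparable to its normalized entropy, so they say little when this is small; see \cite{Hoc} for a recent discussion of zero entropy. The situation for finite orbits is similar. The estimates of Bourgain--Glibichuk--Konyagin and Bourgain \cite{BGK,Bou} give equidistribution for subgroups of $(\ZZ/q\ZZ)^*$ of size $q^{\varepsilon}$.

Here we show that, for large unit rank $r$, the bound $o(\log1/\rho)$ can be replaced by
\[
(\log 1/\rho)^{\alpha}\qquad\text{for every }\alpha>6/\log r .
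\]
The exponent depends neither on the measure nor on the field, and it can be made arbitrarily small by taking the rank large. For finite orbits, the size $q^\varepsilon$ is correspondingly replaced by $\exp((\log q)^\alpha)$. We do not settle the generalized Furstenberg question. Measures of still smaller complexity are not excluded, the rank must exceed a very large absolute constant, and the implied constants are ineffective.

The paper is organized as follows. In Section~\ref{s:win} we state the main result, Theorem~\ref{main}, and introduce \emph{windows}. These are simplices in the logarithmic space of units on which a point is observed. Section~\ref{s:sub} is independent of the dynamics. It contains a case of the Subspace Theorem in which the number of exceptional scales is polynomial in the dimension, Theorem~\ref{sub}. We follow the method of Faltings and W\"ustholz \cite{FW}. The model for the statement is the interval result of Evertse and Ferretti \cite{EF}, whose bound is exponential in the dimension. In Section~\ref{s:holes} we deduce that an orbit cannot stay near the kernel of a character except for an obvious reason. This use of the Subspace Theorem is in the spirit of \cite{BCZ}.

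In Section~\ref{s:bias} we consider points along whose orbits a character has a large average. If there are many of them, then many pairs have the same difference, as in Szemer\'edi's cube lemma, and this produces a set with a larger average. By induction, a chain of overlapping windows carries little more information than two of its links. In Section~\ref{s:grow} we find such chains at most scales by concentration of measure, which is where the rank has to be large, and we pass the remaining scales with Theorem~\ref{sub}. The main theorem and its applications to KMS states and exponential sums are obtained in Section~\ref{s:kms}.

\section{Windows and local information}\label{s:win}

Let $K$ be a number field, $S$ a finite set of places containing the archimedean ones, and $\OO$ the ring of $S$-integers. Write $s=|S|=r+1$ and $K_S=\prod_{v\in S}K_v$, and let $\|\cdot\|_v$ be the modulus of $K_v$. Let $U$ be a subgroup of finite index in $\OO^*$. We assume that
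\begin{equation}\label{irr}
\text{some $g\in U$ satisfies $\QQ(g^n)=K$ for all $n\ge1$.}
\end{equation}
The group $U$ acts on the dual $X$ of a nonzero ideal $\fa$ of $\OO$. After rescaling, $X=K_S/\fd$ for an ideal $\fd\subseteq\OO$, and the action is by multiplication. For $a\in\RR^S$ put
\[
|a|=\sum_v a_v,\qquad \tilde B(a)=\{y\in K_S:\|y_v\|_v\le e^{-a_v}\text{ for all }v\},
\]
and let $B(a)$ be the image of $\tilde B(a)$ in $X$. With $\one=(1,\dots,1)$, the ball of radius $\rho$ is $B_\rho=B(\log(1/\rho)\one)$. Another usual choice of metric would change $\log1/\rho$ by a bounded factor, which does not affect our statements.

\begin{theorem}\label{main}
There is an absolute constant $r_0$ such that the following hold whenever $r\ge r_0$ and $\alpha>6/\log r$.
\begin{enumerate}
\item[(i)] If $\mu$ is a $U$-invariant probability measure on $X$ that is singular to Haar measure, then for $\mu$-almost every $x$ and all sufficiently small $\rho$,
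\begin{equation}\label{bound}
\mu(x+B_\rho)\ge\exp\big(-(\log1/\rho)^\alpha\big).
\end{equation}
\item[(ii)] For every nontrivial character $\chi$ of $X$ and every $c>0$ there are $\kappa,\rho_0>0$ with this property. If $\mu$ is any $U$-invariant probability measure with $|\hat\mu(\chi)|\ge c$, and $\rho\le\rho_0$, then the set of $x$ satisfying \eqref{bound} has measure at least $\kappa$.
\end{enumerate}
\end{theorem}

In proving this we may assume that $U$ is torsion-free. The map $\lambda(u)=(\log\|u\|_v)_v$ then embeds $U$ as a lattice in $\HH=\{z\in\RR^S:|z|=0\}$, and $uB(a)=B(a-\lambda(u))$. Throughout, $r$ exceeds a sufficiently large absolute constant. The letter $C$ and implied constants may depend on $K,S,U,\fa$ and on parameters already fixed, but never on a measure or a scale.

A \emph{window} is a vector $a\in\ZZ^S$ of \emph{size} $|a|>0$. We picture it as the simplex $\Delta(a)=\{z\in\HH:z\le a\}$, whose volume is proportional to $|a|^r$. Windows \emph{meet} if their simplices do. The \emph{hull} of a family of windows is their coordinatewise maximum, written with $\vee$, and $\wedge$ denotes the minimum. A family $(a_i)$ \emph{determines} $a$ if $\bigcap_i B(a_i)\subseteq B(a)$. By the product formula,
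\begin{equation}\label{glue}
\text{if $|a\wedge a'|>2s$, then $\{a,a'\}$ determines $a\vee a'$.}
\end{equation}
We also put $a^-=a-\lfloor |a|/r^3\rfloor\one$.

For each window $a$, a maximal separated set gives a partition of $X$ into at most $Ce^{|a|}$ Borel sets, the \emph{$a$-pieces}, with two properties. The difference of two points of a piece lies in $B(a+2\cdot\one)$, and each translate of $B(a)$ meets at most $C$ pieces. The \emph{information} of a Borel probability measure $\mu$, not necessarily invariant, is
\[
I(x;a)=-\log\mu(x+B(a)).
\]
It increases with $a$. The set $\{x:I(x;a)\le f\}$ meets at most $Ce^f$ pieces, and a piece containing a point with $I(x;a)>f$ has measure less than $e^{-f}$. In particular $\mu\{x:I(x;a)>2|a|\}\le Ce^{-|a|}$.

\begin{lemma}\label{subadd}
If $a_1,\dots,a_n$ determine $a$, then for all $f$ and $E$,
\[
\mu\{x: I(x;a_i)\le f\text{ for all }i,\ I(x;a)>nf+E\}\le C^ne^{-E}.
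\]
\end{lemma}
\begin{proof}
The set is covered by at most $C^ne^{nf}$ intersections of pieces that meet it. Each has its differences in $B(a)$, and hence has measure at most $e^{-nf-E}$.
\end{proof}

\section{A Subspace Theorem with few exceptional scales}\label{s:sub}

Let $\tau$ be a power of $2$, and let $(a_i)_{i\in J}$ be a finite family of windows of size at least $2\tau$, with hull $a_J$. Call it \emph{$\tau$-heavy} if $|J|\ge2$ and
\[
\sum_{i\in J}|a_i|-|a_J|\ge(|J|-1)\tau,
\]
and \emph{$\tau$-critical} if it is minimal with this property. A nonempty family that is not heavy satisfies $\sum(|a_i|-\tau)\le|a_J|$.

For $k\ge2$, let $\E_k$ be the set of $\tau$ for which there exist a $\tau$-critical family with $|a_J|\le k\tau$, a point $y\in K_S$, and elements $\gamma_i\in\OO$, not all equal, with $y-\gamma_i\in\tilde B(a_i)$. These sets increase with $k$.

\begin{theorem}\label{sub}
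There is $C=C(K,S)$ such that $|\E_k|\le Ck^8$ for all $k\ge2$.
\end{theorem}

We recall the results that we need. Heights $h$ are absolute and logarithmic, with Euclidean norms at infinity. For varieties we use the Faltings height, which is nonnegative. The constant $C_0$ is absolute.

(A) Consider finite-dimensional $\overline\QQ$-spaces with one descending filtration for each $v\in S$. The slope of such a space is the sum over $v$ of the mean weights. It is semistable if no subspace has larger slope, equivalently if no nonzero quotient has smaller slope. There is a unique largest subspace of maximal slope, and tensor products of semistable spaces are semistable \cite[\S4]{FW}, \cite{Tot}.

(B) An $n$-dimensional subspace $\mathcal S$ of $\overline\QQ^N$ has a basis whose heights sum to at most $h(\mathcal S)+n\log n+1$ \cite{Zha,GR}. Here $h(\mathcal S)$ is at most the sum of the heights of independent linear equations defining $\mathcal S$.

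(C) Consider a product of $m\ge2$ projective spaces of positive dimensions with sum $N$. Let $0<\epsilon\le1$, $\Theta\ge(2N/\epsilon)^{C_0N}$ and $d_j/d_{j+1}\ge\Theta$. Suppose that $G\neq0$ has multidegree $(d_j)$, and that all its derivatives of orders $(e_j)$ with $\sum e_j/d_j\le\epsilon$ vanish at $(\xi_j)$. Then $G$ vanishes on a product of irreducible varieties $Z_j'\ni\xi_j$ with $\deg Z'_j\le\Theta$ and $d_jh(Z_j')\le\Theta(d_1+h(G))$. This is Faltings' Product Theorem in the form of \cite[Theorems 1 and 2]{Eve}, applied to $N+2$ equally spaced values of the index.

(D) Let $Z,Z'\subseteq\mathbb P^n$ be irreducible. Each component of $Z\cap Z'$ has degree at most $\deg Z\deg Z'$ and height at most $h(Z)\deg Z'+h(Z')\deg Z+C_0n^2\deg Z\deg Z'$ \cite[Th\'eor\`eme 3]{Phi}. The points of height at most $h(Z)+1$ are Zariski dense in $Z$ \cite[Theorem 5.2]{Zha}.

\begin{proof}[Proof of Theorem~\ref{sub}]
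In this proof all constants are independent of $k$.

\emph{Step 1: semistability.} Take a critical family with $|a_J|\le k\tau$. Minimality gives $|J|\le k$. Give the variable $X_i$ the weight $a_{i,v}$ at $v$, and let $V_J$ be the space of forms $\sum c_iX_i$ with $\sum c_i=0$, with the induced filtrations. If $i(v)$ maximizes $a_{i,v}$, then the forms $X_i-X_{i(v)}$, $i\ne i(v)$, are a basis adapted to the filtration at $v$, with weights $a_{i,v}$. These weights lie in an interval of length $k\tau$, and
\begin{equation}\label{small}
\|\gamma_i-\gamma_{i(v)}\|_v\le4e^{-a_{i,v}}.
\end{equation}
The slope of $V_J$ is $(\sum|a_i|-|a_J|)/(|J|-1)\ge\tau$.

We claim that $V_J$ is semistable; compare \cite[\S15]{EF}. Let $W$ be its largest subspace of maximal slope, and let $A=W^\perp\subseteq\overline\QQ^J$. Then $A$ contains the constants. If $u\in A$ has no zero coordinate, coordinatewise multiplication by $u$ preserves the filtrations and maps $W$ into $V_J$. So $uW=W$, and hence $uA\subseteq A$. Such $u$ span $A$, so $A$ is a unital algebra. It therefore consists of the functions constant on the blocks $J'$ of a partition, and $W=\bigoplus V_{J'}$. Some nonzero summand has slope at least $\tau$, and criticality forces $J'=J$.

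\emph{Step 2: parameters.} Put $m=64s^3k^2$. Choose powers of two $\sigma\in[\frac1{16k},\frac1{8k}]$ and $T\in[4mk\log\frac1\sigma,8mk\log\frac1\sigma]$. Put $\epsilon=\sigma/T$ and $\Theta=\exp(Ck^3\log k)$ with $C$ large. If the theorem fails, there are $\tau_1,\dots,\tau_m\in\E_k$ with
\[
\tau_1\ge\Theta^{(k+4)mk+3},\qquad \tau_{j+1}\ge\Theta\tau_j .
\]
Let $J_j$ and $V_j$ be the corresponding index sets and spaces. By \eqref{glue} and its proof, $|J_j|\ge3$. We use the differences $X_i-X_{i_0}$ as coordinates, so that the $\gamma_i$ give a nonzero $S$-integral vector $\xi_j$ and a point of a projective space of positive dimension. Let $d$ be a very large power of $2$, and put $d_j=d/\tau_j$, $\R_j=\Sym^{d_j}V_j$ and $\R=\bigotimes\R_j$.

\emph{Step 3: the auxiliary polynomial.} Suppose that $Z_j\ni\xi_j$ are irreducible, with $h(Z_j)+1\le H\tau_j/\tau_1$ and $1\le H\le\tau_1/\Theta^2$. We construct $G\in\R$ of height at most $\Theta Hd_1$ that satisfies the vanishing hypothesis of (C) at $\xi=(\xi_j)$ but does not vanish on $Z=\prod Z_j$.

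Let $Q_j(e)$ be the quotient of $\R_j$ by the forms whose derivatives of order at most $e$ all vanish on $Z_j$. Since $Z_j$ contains a point, $\dim Q_j(e)\ge(e/d_j)^k\dim\R_j$. Divide $[\sigma d_j,2\sigma d_j]$ into $T$ equal intervals. One of them, say $[e_j,e_j']$, satisfies $\dim Q_j(e_j')\le e^{1/(4m)}\dim Q_j(e_j)$. Put $Q=\bigotimes Q_j(e_j')$ and $Q_0=\bigotimes Q_j(e_j)$. Then
\[
\dim Q_0\ge\tfrac34\dim Q,\qquad \dim Q\ge\sigma^{mk}\dim\R .
\]
By (A), each $Q_j(e'_j)$ has slope at least $d_j\tau_j=d$. The weight at $v$ of a random element of an adapted product basis of $Q$ is a sum of $m$ independent variables, each with range at most $kd$. Let $w_v$ be its mean minus $md/(4s)$, so that $\sum w_v\ge\frac34md$. By Chebyshev's inequality, the elements of weight at least $w_v$ at $v$ form a subspace of codimension at most $\dim Q/(4s)$. The intersection of these $s$ subspaces therefore has an image in $Q_0$ of dimension at least $\frac12\dim Q$.

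Let $\mathcal S\subseteq\R^S$ consist of the tuples $(F_v)$ such that $F_v$ has weight at least $w_v$ at $v$ and all the $F_v$ have the same image in $Q$. This space is defined by the vanishing of coefficients in adapted bases, and by the equality of divided derivatives at points of $Z$. By (D) we may use only points whose $j$th component has height at most $H\tau_j/\tau_1$. Thus each equation has height at most $CmHd_1\log k$.

Take a basis of $\mathcal S$ as in (B). At least $\frac12\dim Q$ of its members have nonzero image in $Q_0$. So one of these, $F=(F_v)$, has height at most $C\sigma^{-mk}mHd_1\log k\le\Theta^{1/2}Hd_1$.

Let $\partial$ be a divided derivative of order at most $e_j'$ in the $j$th group of variables, for each $j$. The number $\vartheta=\partial F_v(\xi)$ does not depend on $v$. The polynomial $\partial F_v$ has weight at least $w_v-\sum_j o_j\,a_{J_j,v}$ at $v$, where $o_j\le2\sigma d_j$ are the orders of $\partial$. Estimate $\vartheta$ using $F_v$ and \eqref{small} at the places above $v\in S$, and using the integrality of $\xi$ elsewhere. If $\vartheta\neq0$, the product formula gives
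\[
0\le[K:\QQ]h(F)+Cd_1\log k-\tfrac34md+2\sigma kmd\le Cd/\Theta-\tfrac12md,
\]
which is false. So all these derivatives vanish at $\xi$.

On the other hand, some divided derivative of $F_v$ of orders at most $(e_j)$ does not vanish on $Z$. Multiply it by a monomial that is nonzero at $\xi$ to restore the multidegree. Since $e'_j-e_j=\epsilon d_j$, the result is the required $G$.

\emph{Step 4: descent.} Start with the full projective spaces and $H=\Theta$. Apply (C) to $G$. Since $G$ does not vanish on $Z$, we have $Z_j\not\subseteq Z_j'$ for some $j$. Replace $Z_j$ by a component of $Z_j\cap Z_j'$ through $\xi_j$. Each factor is cut fewer than $k$ times, so its degree stays below $\Theta^k$. By (D), it suffices to multiply $H$ by $\Theta^{k+4}$ at each step. Our bound on $\tau_1$ permits $mk$ steps, and each step lowers $\dim Z$, which was initially less than $mk$. This is a contradiction.
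\end{proof}

\begin{corollary}\label{closure}
Let $\tau\notin\E_k$, and let $a_i\le b$ be finitely many windows with $|a_i|\ge2\tau$ and $|b|\le k\tau$.
\begin{enumerate}
\item[(i)] If $y-\gamma_i\in\tilde B(a_i)$ for distinct $\gamma_i\in\fd$, then $\sum(|a_i|-\tau)\le|b|$.
\item[(ii)] The family can be partitioned into classes whose hulls $h$ are determined by the family and satisfy $\sum(|h|-\tau)\le|b|$.
\end{enumerate}
\end{corollary}
\begin{proof}
A heavy family contains a critical one, which gives (i). For (ii), declare $i\sim i'$ if $\gamma_i=\gamma_{i'}$ in every solution $y\in K_S$, $(\gamma_j)\subseteq\fd$ of the system $y-\gamma_j\in\tilde B(a_j)$. The hulls of the classes are determined by the family. They contain no critical subfamily, since its members would come from a single class.
\end{proof}

Put $M=2\lfloor r^{1/4}/2\rfloor$, and let $\tau_l$ from now on be the power of two in $[M^l,2M^l)$. Let $k_l$ be the largest $k\in[2,l]$ such that $\E_k\cap[M^l,kM^l]=\emptyset$, with $k_l=1$ if there is none. By Theorem~\ref{sub}, at most $Ck^9$ values of $l$ have $k_l<k$. Hence
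\begin{equation}\label{sum}
\sum_l k_l^{-10}<\infty .
\end{equation}

\section{Holes in an orbit}\label{s:holes}

Fix $v_0\in S$, and identify $\HH$ with $\RR^r$ by omitting this coordinate. A \emph{node} of level $l\ge1$ is a cube $Q=p+[0,M^l)^r$ with $p\in M^l\ZZ^r$. The nodes form a tree with $M^r$ children at each vertex. Define windows $\hat b(Q)$ and $b(Q)$ by
\[
\hat b(Q)_v=b(Q)_v=p_v+M^l\quad(v\ne v_0),\qquad \hat b(Q)_{v_0}=-\sum p_v,\qquad b(Q)_{v_0}=-\sum p_v-\tfrac12rM^l .
\]
Their sizes are $rM^l$ and $\frac12rM^l$. The first is the smallest window whose simplex contains $Q$.

Fix a nontrivial character $\chi$ of $X$ and a fundamental parallelepiped $\Pi$ for $\lambda(U)$. For $z\in\lambda(u)+\Pi$ put $u(z)=u$ and $\chi_x(z)=\chi(ux)$. Thus $\chi_{x+x'}=\chi_x\chi_{x'}$.

Let $t\in X$ have the lift $y\in K_S$, and let $b$ be a window. For $\gamma\in\fd$, let $h_\gamma$ be the largest integer vector $h\le b$ with $y-\gamma\in\tilde B(h)$. The $h_\gamma$ of positive size are the \emph{holes of $t$ in $b$}. They record where the orbit of $t$ is close to $0$.

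\begin{lemma}\label{nc}
For every $\delta>0$ there are an integer $q\ge1$ and $\eta,\theta>0$ such that the following holds for large $\ell$. Let $P$ be a node of side $\ell$ with $\hat b(P)\le b-\ell\one$. If $\hat b(P)$ meets no hole of $qt$ in $b$ of size at least $\theta\ell$, then $|\chi_t-1|\ge\eta$ on all but a proportion $\delta$ of $P$.
\end{lemma}
\begin{proof}
First let $q$ be arbitrary, and let $p$ be a large integer. If $z\in P$ and $u(z)qt\in B(p\one)$, then $z$ lies in a hole of $qt$ whose size is between $p$ and $\theta\ell$.

Consider the holes meeting $P$ with size in $[4M^l,4M^{l+1})$, and put $k=\min(k_l,\lfloor\ell/M^l\rfloor)$. This number is large if $p$ is large and $\theta$ is small. We can distribute these holes among $O((\ell/kM^l)^r)$ windows of size at most $k\tau_l$. By Corollary~\ref{closure}(i), each of these windows contains at most $k$ of them. So they cover a proportion $O(k^{1-r})$ of $P$. Summing over $l$ and using \eqref{sum}, we can fix $p$ and $\theta$, independently of $q$, so that $u(z)qt\in B(p\one)$ on at most a proportion $\delta/4$ of $P$.

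Take $g$ as in \eqref{irr}. By Szemer\'edi's theorem \cite{Sze} there is $N$ such that every subset of $\{1,\dots,N\}$ of density at least $\delta/4$ contains an arithmetic progression of length $[K:\QQ]$. Regard $\chi$ as an element of $\fa$. Along such a progression the elements $g^j\chi$ span $K$ over $\QQ$. Hence there is $\omega\neq0$ such that their $\ZZ$-span always contains $\omega\OO_K$, where $\OO_K$ is the ring of integers. Choose $q$ with $q\fa\subseteq\omega\OO$.

There is a finite set $\Psi\subseteq\fa$ such that $B(p\one)$ contains every point at which all the characters in $\Psi$ are close enough to $1$. Choose $u_0\in U$ with $u_0q\Psi\subseteq\omega\OO_K$. Then, for small $\eta$, if $|\chi(g^jx)-1|<\eta$ for at least $\delta N/4$ values of $j\le N$, we have $u_0qx\in B(p\one)$. Averaging over $j$, we find that $|\chi_t-1|<\eta$ on at most a proportion $\delta/2+O(1/\ell)$ of $P$.
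\end{proof}

Call a family of windows $h\le b$ \emph{deficient in $b$} if $\sum|h|\le1.1|b|$ and no member satisfies $h\ge b^-$.

\begin{lemma}\label{geom}
Let $\theta>0$, and let $\ell$ be a large power of $M$ with $\ell/|b|$ sufficiently small. Given two families that are deficient in $b$ and whose members have size at least $\theta\ell$, there is a node $P$ of side $\ell$ such that $\hat b(P)\le b-\ell\one$ and $\hat b(P)$ meets no member of either family.
\end{lemma}
\begin{proof}
It suffices to find a point of $\Delta(b-2r\ell\one)$ outside all the simplices $\Delta(h+2r\ell\one)$. We measure volume relative to $\Delta(b)$, and let $\ell/|b|\to0$.

Each family has at most one member of size greater than $0.6|b|$. Its enlargement misses one of the slabs $\{z\in\Delta(b):z_v>b_v-|b|/(2r^3)\}$. Any two of these slabs intersect in volume at least $r^{-7}$. The other members of size at least $20rs\ell$ have enlargements of total volume at most $3\cdot0.7^{r-1}$, which is less than $\frac12r^{-7}$. There are $O(|b|/\ell)$ remaining members, each with an enlargement of volume $O((\ell/|b|)^r)$. These, and the layer along the boundary of $\Delta(b)$, contribute $o(1)$.
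\end{proof}

\section{Bias and information}\label{s:bias}

A \emph{weight} is a Borel function $\psi$ on $\HH$ with $|\psi|\le1$. Let $\bias_\psi(x,Q)$ be the average of $\operatorname{Re}(\psi\chi_x)$ over the node $Q$. Put $\alpha_0=6/\log r$. The main technical result is the following; it does not assume invariance, and all its constants are independent of $\psi$ and $\mu$.

\begin{proposition}\label{P}
For every $c>0$ the following statement holds.

$\mathrm P(c)$: For each $\alpha>\alpha_0$ there is $\theta>0$ with this property. Let $Q$ be a node of sufficiently large side $L$, let $\psi$ be a weight, and let $\mu$ be a probability measure on $X$. Outside a set of measure at most $1/L$, every $x$ with $\bias_\psi(x,Q)\ge c$ has a window $h\le\hat b(Q)$ with $|h|\ge\theta L$ and $I(x;h)\le L^\alpha$.
\end{proposition}

The statement is vacuous for $c>1$, and we shall prove it by downward induction on $c$. In this section we draw two consequences of the induction hypothesis.

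\begin{lemma}\label{spread}
Assume $\mathrm P(c)$, and let $\alpha>\alpha_0$ and $\theta>0$. There is $i_1$ such that the following holds for large $l$, with $\ell=M^{l-i_1}$.

Let $M^{l-1}\le|b|\le rM^l$, and let $\mathcal H$ be a family deficient in $b$ whose members have size at least $\theta\ell$. Let $\mathcal P$ be the set of nodes $P$ of side $\ell$ such that $\hat b(P)\le b-\ell\one$ and $\hat b(P)$ meets no member of $\mathcal H$. Then, for all $\psi$ and $\mu$,
\[
\mu\{x:\bias_\psi(x,P)\ge c\text{ for all }P\in\mathcal P,\ I(x;b^-)>M^{\alpha l}\}\le CM^{-l}.
\]
\end{lemma}
\begin{proof}
Fix $\alpha'\in(\alpha_0,\alpha)$, and decrease $\theta$ so that it serves in $\mathrm P(c)$ for $\alpha'$. Choose $i_1$ so that Lemma~\ref{geom} applies. Then $|\mathcal P|$ is bounded. Outside a set of measure $CM^{-l}$, each point $x$ under consideration has windows $h_P\le\hat b(P)$, for $P\in\mathcal P$, with $|h_P|\ge\theta\ell$ and $I(x;h_P)\le\ell^{\alpha'}$.

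Apply Corollary~\ref{closure}(ii) to these windows, with $\tau\in[\theta\ell/22,\theta\ell/11]$. Here $k$ is bounded, so $\tau\notin\E_k$ for large $l$. The resulting hulls have total size at most $1.1|b|$, and each $\hat b(P)$, $P\in\mathcal P$, meets one of them. By Lemma~\ref{geom} they do not form a deficient family. So $(h_P)$ determines $b^-$. There are at most $M^{Cl}$ possibilities for $(h_P)$, and we conclude by applying Lemma~\ref{subadd} to each, with $E=l^2$.
\end{proof}

Now fix $c_0\in(0,1)$. Take $q,\eta,\theta$ from Lemma~\ref{nc} with $\delta=c_0/4$, where we may assume $\eta<1$. Put
\[
\nu_0=(1-\eta^2/4)^{-1/2}-1,\qquad\eta_0=\nu_0c_0/12 .
\]
To prove Proposition~\ref{P} it is enough to show that $\mathrm P(c+\eta_0)$ implies $\mathrm P(c)$ for $c_0\le c\le1$. So assume $\mathrm P(c+\eta_0)$, fix $\alpha'>\alpha_0$, and take $i_1$ from Lemma~\ref{spread} for $c+\eta_0$, $\alpha'$ and $\theta$.

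Given $\psi$, call a node $Q$ of level $l$ \emph{regular for $x$} if $\bias_\psi(x,P)\ge c-\eta_0$ for all nodes $P\subseteq\Delta(\hat b(Q))$ of level $l-i_1$.

\begin{lemma}\label{extend}
Let $Q$ have large level $l$. Let $a,a'\le\hat b(Q)$ be windows with $|a\wedge a'|>2s$, and suppose that $b=a\vee a'$ has size at least $M^{l-1}$. For all $F,f,E\ge0$, the set $Z$ of points $x$ for which $Q$ is regular and
\[
I(x;a)\le F,\qquad I(x;a')\le f,\qquad I(x;b^-)>\max(F,2f+M^{\alpha'l})+E
\]
has measure at most $Ce^{-E}$.
\end{lemma}
\begin{proof}
Choose a maximal set $Z_1\subseteq Z$ such that neither $y-y'$ nor $q(y-y')$ lies in $B(b^-)$ for distinct $y,y'\in Z_1$. Then $Z$ is covered by $C|Z_1|$ of the $b^-$-pieces. It therefore suffices to prove that
\[
|Z_1|\le Ce^F+Ce^{2f}\exp(M^{\alpha'l}).
\]
All but $Ce^F$ of the points $y\in Z_1$ have a partner $y'\ne y$ in $Z_1$ that lies in the same $a$-piece. Choose one partner for each. Sort these points by the $a'$-pieces of $y$ and $y'$, which gives at most $Ce^{2f}$ classes. We show that each class $Y$ has $\log|Y|\le M^{\alpha'l}$.

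Fix $y_0\in Y$ and put $t=y_0'-y_0$. For $y\in Y$, the element $y'-y-t$ lies in both $B(a)$ and $B(a')$, hence in $B(b)$ by \eqref{glue}. Let $\ell=M^{l-i_1}$, and let $\mathcal H$ consist of the holes of $qt$ in $b$ of size at least $\theta\ell$. Since $qt\notin B(b^-)$, Corollary~\ref{closure}(i) with $\tau\in[\theta\ell/22,\theta\ell/11]$ shows that $\mathcal H$ is deficient in $b$. Let $\mathcal P$ be as in Lemma~\ref{spread}.

On each $P\in\mathcal P$ we have $\chi_{y'}=\chi_y\chi_t+o(1)$, uniformly as $l\to\infty$. Put $\phi=\psi(1+\chi_t)/2$. Since $Q$ is regular for both $y$ and $y'$,
\[
\bias_\phi(y,P)\ge c-2\eta_0\ge c_0/2 .
\]
Let $\psi'=(1+\nu_0)\phi$ where $|\chi_t-1|\ge\eta$, and $\psi'=\phi$ elsewhere. Then $\psi'$ is a weight, and it does not depend on $y$. By Lemma~\ref{nc},
\[
\bias_{\psi'}(y,P)\ge\bias_\phi(y,P)+\nu_0\big(\bias_\phi(y,P)-c_0/4\big)\ge c+\eta_0 .
\]
Apply Lemma~\ref{spread} to $\psi'$ and the uniform measure on $Y$. For this measure every point of $Y$ has information $\log|Y|$ at $b^-$. Hence $\log|Y|\le M^{\alpha'l}$.
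\end{proof}

\section{Growth of windows in high rank}\label{s:grow}

In this section we complete the induction. We may assume that $\alpha_0<\alpha'<\alpha<1$. Let $Q_0$ be a node of large level $n$ and side $L=M^n$. We may also assume that $\psi$ vanishes outside $Q_0$. Put $n_1=\lceil(\alpha-\alpha')n/3\rceil$. We consider nodes in $Q_0$ of level at least $n_1$, and windows below $\hat b(Q_0)$.

Discard all $x$ that lie in one of the following sets:
\begin{itemize}
\item a set from Lemma~\ref{extend}, or from Lemma~\ref{subadd} for a family of at most $n^8$ windows, with $E=n^{10}$ and integers $F,f\le L^2$;
\item a set $\{I(\,\cdot\,;a)>2|a|\}$ with $|a|\ge M^{n_1}$.
\end{itemize}
There are $\exp(O(n^9))$ such sets, so their union has measure at most $1/L$. Fix one of the remaining points $x$ with $\bias_\psi(x,Q_0)\ge c$. The rest of the argument is deterministic. Define
\[
\cost(Q)=\min\{I(x;h):h\le b(Q),\ |h|\ge\tfrac34|b(Q)|\},\qquad d_0=r^{1/3}.
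\]
There are two ways of bounding the cost of a node by the costs of its descendants. The first is much cheaper, and the second needs no regularity.

\begin{lemma}\label{R1}
Let $Q$ be a regular node of level $l>n_1$, and let $\max(M^{n_1},M^{\alpha'l})\le f\le L$. If at least a proportion $e^{-d_0}$ of its children have cost at most $f$, then $\cost(Q)\le4f$.
\end{lemma}
\begin{proof}
Let $w$ be the side of a child. Index the children by $z\in\{0,\dots,M-1\}^r$, write $b_z$ for their windows $b(\cdot)$, and let $A$ be the set of those of cost at most $f$. Note that $|b_z\wedge b_{z'}|\ge\frac12rw-\|z-z'\|_1w$. By the bounded differences inequality \cite{McD}, a uniformly random $z$ has $\ell^1$-distance greater than $r/24$ from $A$ with probability at most
\[
\exp\big(d_0-r/(1152M^2)\big).
\]

Choose independent uniform points $z^1,\dots,z^{16}$. Pass from each to the next by replacing the coordinates in fixed blocks of at most $r/(24M)$. This gives a path of $T\le400M$ points, each uniformly distributed, with steps of length at most $r/24$. With probability at least $0.9$, all of them are within $r/24$ of $A$.

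The amount by which $\bigvee_j b_{z^j}$ falls short of $b(Q)$, summed over the coordinates, is at most $w$ times
\[
\sum_{v\ne v_0}\Big(M-1-\max_jz^j_v\Big)+\Big(\sum_{v\neq v_0}z^1_v-\tfrac12r(M-1)\Big)^+ .
\]
This has expectation at most $rM/17+M\sqrt r$, so it is at most $rM/10$ with probability at least $1/3$. Fix a path with both properties.

Replace each point of the path by a nearby point of $A$, and let $h_1,\dots,h_T$ be windows attaining the costs of these children. Consecutive children are at distance at most $r/8$. Each $h_i$ falls short of its window $b_z$ by at most $rw/8$. Therefore $|h_i\wedge h_{i+1}|\ge rw/8$.

Put $a_1=h_1$ and $a_{i+1}=(a_i\vee h_{i+1})^-$. All these shrinkings together remove at most $TsMw/r^2\le w$, summed over the coordinates. So $|a_i\wedge h_{i+1}|>2s$, and Lemma~\ref{extend} applies at every step. It gives
\[
I(x;a_T)\le2f+M^{\alpha'l}+2Tn^{10}\le4f .
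\]
Finally, $a_T$ falls short of $b(Q)$ by at most $rMw/10+5rw\le\frac14|b(Q)|$. So $a_T\wedge b(Q)$ gives the required bound.
\end{proof}

\begin{lemma}\label{R2}
Let $Q$ have level $l+i$, where $l\ge n_1$ and $i\ge1$. Put $N=M^i$, and suppose that $N\le n$, $\tau_l\notin\E_{rN}$ and $M^{n_1}\le f\le L$. Let $\nu$ be a probability measure on the descendants of $Q$ of level $l$ and cost at most $f$. If, for $1\le j\le i$, each node $j$ levels below $Q$ has $\nu$-mass at most $(e^{d_0}M^{-r})^j$, then $\cost(Q)\le N^9f$.
\end{lemma}
\begin{proof}
Let $w$ be the side of $Q$, and for $P$ in the support of $\nu$ let $h_P$ attain the cost of $P$. Call a window $h\le\hat b(Q)$ \emph{short} if $|h|\ge3rw/(8N)$ and $|h\wedge b(Q)|<\frac34|b(Q)|$. We claim that every short $h$ satisfies
\begin{equation}\label{frost}
\nu\{P:h_P\le h\}\le |h|/(Mrw).
\end{equation}

Suppose first that $rwM^{-j-1}<|h|\le rwM^{-j}$ with $1\le j\le i$. Consider the nodes $j$ levels below $Q$ that contain such a $P$. Their windows $\hat b(\cdot)$ all meet $h$, so their mutual $\ell^1$-distances are at most $6r$ times their side. Hence there are at most $40^r$ of them, and their total mass is at most $40^r(e^{d_0}M^{-r})^j\le M^{-j-2}$.

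Now suppose that $|h|>rw/M$. For a child $z$ of $Q$ put $F(z)=\sum_v(b_{z,v}-h_v)^+$. If this child contains such a $P$, then $F(z)\le rw/M$. Put $e_v=(b(Q)_v-h_v)^+$, so that $\sum e_v>rw/8$, and let $z$ be uniform. For $v\ne v_0$, the coordinate $b_{z,v}$ is within $w/20$ of $b(Q)_v$ with probability at least $1/20$. The coordinate $b_{z,v_0}$ has mean $b(Q)_{v_0}$. So the mean of $F$ is at least
\[
\tfrac1{20}\Big(\sum e_v-\tfrac1{20}rw\Big)\ge\tfrac1{300}rw .
\]
Changing one coordinate of $z$ changes $F$ by at most $2w$. By \cite{McD}, $F(z)\le rw/M$ holds for at most a proportion $e^{-c_1r}$ of the children, where $c_1>0$ is absolute. These have mass at most $e^{d_0-c_1r}\le M^{-2}$. This proves \eqref{frost}.

The sets $\{P:h_P\le h\}$ form a class of Vapnik--Chervonenkis dimension at most $s$. By the uniform law of large numbers \cite[Chapters 3--4]{DL}, some sample of $N^8$ nodes has an empirical measure that differs from $\nu$ on each of these sets by at most $C_0\sqrt s/N^4\le1/(100N)$, with $C_0$ absolute. Every short $h$ therefore has empirical mass at most $|h|/(4rw)$.

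Apply Corollary~\ref{closure}(ii) to the windows $h_P$ of the sample, with $\tau=\tau_l$ and $b=\hat b(Q)$. The hulls have total size at most $2rw$ and account for the whole sample, so they are not all short. Thus the sample determines a window $h\le b(Q)$ with $|h|\ge\frac34|b(Q)|$. By Lemma~\ref{subadd}, $I(x;h)\le N^8f+2n^{10}\le N^9f$.
\end{proof}

\begin{lemma}\label{good}
There is a constant $C_1$ such that at least a proportion $\eta_0/4$ of the points of $Q_0$ lie in at most $C_1$ irregular nodes.
\end{lemma}
\begin{proof}
Let $\varphi=\operatorname{Re}(\psi\chi_x)$, and let $\varphi_l$ be its conditional expectation on the nodes of level $l$. We have $\varphi_n\ge c$ on $Q_0$ and $\varphi\le1$. By optional stopping, $\varphi_l\ge c-\eta_0/2$ holds for all $l\le n$ on at least a proportion $\eta_0/2$ of $Q_0$.

If such a point lies in an irregular node of level $l$, then $\varphi_l$ differs there by at least $\eta_0/2$ from the value of $\varphi_{l-i_1}$ on one of boundedly many nearby nodes. By Markov's inequality it suffices to show that the squares of these differences, summed over $l$, have integral $O(\|\varphi\|_2^2)$.

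By orthogonality, $\sum_l\|\varphi_{l-i_1}-\varphi_l\|_2^2\le i_1\|\varphi\|_2^2$. To compare neighbouring nodes, write $\varphi_l=\sum_{j\ge l}D_j$, where $D_j=\varphi_j-\varphi_{j+1}$. For a fixed $z\in\ZZ^r$,
\[
\|D_j(\cdot+M^lz)-D_j\|_2\le CM^{(l-j)/2}\|D_j\|_2,
\]
because $D_j$ is constant on the nodes of level $j$. Young's inequality now gives $\sum_l\|\varphi_l(\cdot+M^lz)-\varphi_l\|_2^2\le C\|\varphi\|_2^2$.
\end{proof}

Call the points provided by Lemma~\ref{good} \emph{good}. A node of level $l$ is \emph{cheap} if it contains a good point and has cost at most
\[
f_l=M^{2n_1+\alpha'l}.
\]
It is \emph{terminal} if it is cheap and has no cheap proper ancestor in $Q_0$.

\begin{lemma}\label{terminal}
There is a constant $m_0$ with this property. Suppose that $l\ge n_1$, $m_0\le m\le n-l$ and $rM^m\le k_l$. Then terminal nodes of level $l$ occupy less than a proportion $M^{-10m}$ of each node of level $l+m$.
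\end{lemma}
\begin{proof}
Suppose not, and consider the tree of height $m$ whose leaves are these terminal nodes. Working upwards, classify the vertices at each height by their regularity and by the dyadic size of their number of children. Keep the class with the most leaves, and trim it so that all its vertices have the same number of children. This loses a factor of at most $2r^2$ at each height.

We obtain a subtree in which the vertices at height $j$ are all regular or all irregular, and each has $e^{-d_j}M^r$ children, where
\[
\sum_{j=1}^md_j\le m(10\log M+\log 2r^2)\le5m\log r .
\]
Since the leaves contain good points, at most $C_1$ heights are irregular.

As in Pliss's lemma, call a height $i$ \emph{light} if $\sum_{i'<j\le i}d_j\le d_0(i-i')$ for all $0\le i'<i$. The other heights can be covered, from the top down, by disjoint intervals on which the average of $d_j$ exceeds $d_0$. So there are at most $\gamma m$ of them, where $\gamma=5r^{-1/3}\log r$.

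Starting at height $0$, pass from each light height to the next. If the gap is $1$ and the upper height is regular, Lemma~\ref{R1} multiplies our bound for the cost by $4$. Otherwise, if the gap is $i$, Lemma~\ref{R2} with the uniform measure on the subtree multiplies it by $M^{9i}$. The gaps of the second kind sum to at most $2\gamma m+C_1$.

The hypotheses on $\E_{rN}$ hold because $rM^m\le k_l$. The hypotheses on $f$ hold because $M^m\le n$ and $n$ is large, so that $f_l\ge M^{\alpha'(l+m)}$ and $nf_l\le L$.

We reach a height $i\ge(1-\gamma)m$ at which all vertices have cost at most
\[
4^mM^{9(2\gamma m+C_1)}f_l\le M^{\alpha_0i}f_l\le f_{l+i}.
\]
The first inequality holds for large $m_0$, since $\log4/\log M<5.6/\log r$ and $\gamma\log r\to0$ as $r\to\infty$. These vertices are cheap proper ancestors of terminal nodes, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P}]
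Every node of level $n_1$ has cost at most $rM^{n_1}\le f_{n_1}$, so every good point lies in a terminal node. Let $i_0\ge m_0$. For $n_1\le l\le n-i_0$, apply Lemma~\ref{terminal} with the largest permissible $m$, which is at least $m_0$ because $k_l\to\infty$. The terminal nodes of these levels occupy at most a proportion
\[
\sum_{l=n_1}^{n-i_0}\Big(M^{-10(n-l)}+(rM/k_l)^{10}\Big)
\]
of $Q_0$. By \eqref{sum}, this is less than $\eta_0/4$ for a suitable constant $i_0$ and all large $n$. So some cheap node has level greater than $n-i_0$. It provides a window $h\le\hat b(Q_0)$ with $|h|\ge M^{-i_0}L$ and $I(x;h)\le f_n\le L^\alpha$. This proves $\mathrm P(c)$ and completes the induction.
\end{proof}

\section{Invariant measures and KMS states}\label{s:kms}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $\alpha'\in(\alpha_0,\alpha)$.

(i): Almost every ergodic component of $\mu$ differs from Haar measure. So for almost every $x$ there are a character $\chi\ne1$, a root of unity $\zeta$ and a rational $c>0$ such that the ergodic averages of $\operatorname{Re}(\zeta\chi_x)$ have a limit greater than $c$. There are countably many such triples. Fix one, and apply Lemma~\ref{spread} with exponent $\alpha'$, $\psi=\zeta$, $\mathcal H=\emptyset$ and $b=M^{l-1}\one$.

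The nodes in $\mathcal P$ have side comparable to $M^l$ and lie at distance $O(M^l)$ from the origin. By the pointwise ergodic theorem, all of them have bias at least $c$ for large $l$. The Borel--Cantelli lemma then gives $I(x;\frac12M^{l-1}\one)\le M^{\alpha'l}$ for all large $l$, and \eqref{bound} follows.

(ii): Choose a constant weight $\psi$ such that $\int\bias_\psi(x,Q)\,d\mu(x)\ge c$ for every node $Q$. The bias is then at least $c/2$ on a set of measure at least $c/2$. Take $\theta$ from $\mathrm P(c/2)$ with exponent $\alpha'$. Let $Q$ have side $L$, the least power of $M$ with $\theta L\ge2s\log(1/\rho)$.

If $\rho$ is small, then for a set of $x$ of measure at least $c/4$ there is $h\le\hat b(Q)$ with $|h|\ge\theta L$ and $I(x;h)\le L^{\alpha'}\le(\log1/\rho)^\alpha$. A fixed positive proportion of the $u$ with $\lambda(u)\in\Delta(\hat b(Q))$ satisfy $\lambda(u)+\log(1/\rho)\one\le h$. For these $u$, invariance shows that $ux$ satisfies \eqref{bound}. Averaging over $u$ and using invariance once more gives the result.
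\end{proof}

Now let $K$ be a number field that is not CM, with ring of integers $R$ and unit rank $r\ge r_0$. Let $R_{\mathfrak m,\Gamma}$ be a congruence monoid, with unit group $U$. Every proper subfield of $K$ has smaller unit rank, so the units with a power in a proper subfield lie in finitely many subgroups of smaller rank. Hence \eqref{irr} holds.

We use the notation of \cite{BLT}. For $\beta>2$, the KMS$_\beta$ states of $C^*_\lambda(R\rtimes R_{\mathfrak m,\Gamma})$ are the convex combinations of states $\varphi_{\beta,\fk,\tau}$. Here $\fk$ is a generalized ideal class and $\tau$ is a tracial state of $C^*(\fa_\fk\rtimes U)$, which restricts to an invariant measure $\mu_\tau$ on $\widehat{\fa}_\fk$. The canonical trace gives an extremal state of type II$_\infty$, which we call the \emph{Haar state} of $\fk$. A finite orbit $O$ and a character of its isotropy group give a state of type I with partition function $|O|\underline N(\fk)^s\zeta_\fk(s-1)$ \cite[Theorem 6.10]{BLT}.

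Theorem~\ref{main}(i) applies to the measure of every extremal state other than the Haar states. Part (ii) has the following consequences, in which $u^x$ is the unitary of translation by $x\in R$ and $\|\cdot\|$ is any norm on $R\otimes\RR$.

\begin{corollary}\label{kms}
Let $\beta>2$ and $\alpha>6/\log r$.
\begin{enumerate}
\item[(i)] If a KMS$_\beta$ state $\varphi$ is not a convex combination of Haar states, then for all large $N$,
\[
\frac1{N^{[K:\QQ]}}\sum_{x\in R,\ \|x\|\le N}|\varphi(u^x)|^2\ge\exp\big(-(\log N)^\alpha\big).
\]
\item[(ii)] Let $O_i\subseteq\widehat{\fa}_\fk$ be finite orbits of points of order $q_i\to\infty$, with $|O_i|\ge\exp((\log q_i)^\alpha)$. Then the $O_i$ equidistribute. For any choice of characters of their isotropy groups, the corresponding type I states converge to the Haar state of $\fk$.
\end{enumerate}
\end{corollary}
\begin{proof}
Fix $\alpha'\in(\alpha_0,\alpha)$.

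(i): The numbers $\varphi(u^x)$ are the Fourier coefficients of a $U$-invariant measure $\mu$ on $\widehat R$. If $\varphi_{\beta,\fk,\tau}$ occurs in $\varphi$, then by \cite[Proposition 4.3]{BLT} the measure $\mu$ dominates a positive multiple of the lift of $\mu_\tau$ to $\widehat R$. Suppose $\mu$ were Haar measure. Then so would be each such $\mu_\tau$, by ergodicity. Each $\tau$ would then be the canonical trace, because every $g\ne1$ in $U$ has only finitely many fixed points. So $\mu$ has a nonzero Fourier coefficient at a nontrivial character.

By Theorem~\ref{main}(ii), $\int\mu(x+B_\rho)\,d\mu(x)\ge\kappa\exp(-(\log1/\rho)^{\alpha'})$ for small $\rho$. Take $\rho=N^{-3}$, and integrate a Fej\'er kernel of order comparable to $N$ against $\mu*\check\mu$.

(ii): For large $i$, a translate of $B_\rho$ with $\rho=q_i^{-3}$ contains at most one point of $O_i$. So \eqref{bound}, with exponent $\alpha'$, fails at every point for the uniform measure on $O_i$. By Theorem~\ref{main}(ii), its nontrivial Fourier coefficients tend to zero. Each $g\ne1$ eventually lies outside the isotropy group of $O_i$, so the traces converge to the canonical trace. The formula in \cite[Proposition 4.3]{BLT} then gives convergence of the states.
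\end{proof}

For $K=\QQ$ we obtain results in Furstenberg's original setting.

\begin{corollary}
Let $p_1,\dots,p_r$ be distinct primes, with $r\ge r_0$, and let $\alpha>6/\log r$.
\begin{enumerate}
\item[(i)] If $\mu$ is a singular probability measure on $\RR/\ZZ$ that is invariant under multiplication by each $p_i$, then $\mu([x-\rho,x+\rho])\ge\exp(-(\log1/\rho)^\alpha)$ for almost every $x$ and all small $\rho$.
\item[(ii)] As $q\to\infty$ through integers prime to $p_1\cdots p_r$,
\[
\max_{(a,q)=1}\Big|\sum_{h\in H}e^{2\pi iah/q}\Big|=o(|H|),
\]
uniformly over the subgroups $H$ of $(\ZZ/q\ZZ)^*$ that contain $p_1,\dots,p_r$ and have $|H|\ge\exp((\log q)^\alpha)$.
\end{enumerate}
\end{corollary}
\begin{proof}
Take $S=\{\infty,p_1,\dots,p_r\}$ and $U=\langle p_1,\dots,p_r\rangle$. An invariant measure on the circle lifts to an invariant measure on the solenoid $X$, and $B_\rho$ projects into $[-\rho,\rho]$. Part (i) is now Theorem~\ref{main}(i). For part (ii), apply Theorem~\ref{main}(ii) to the lift of the uniform measure on $aH/q$, with $\rho=1/(3q)$ and a slightly smaller exponent.
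\end{proof}

\end{document}
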